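# Exact universality of nearly integrable Hamiltonian flows and of geodesic flows on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago, Chen and Ivanov proved that every completely integrable Hamiltonian has $C^\infty$-small perturbations with positive metric entropy. We show that such perturbations realize *every* symplectomorphism of the ball *exactly* as a first return map. For geodesic flows on surfaces the perturbation can be a conformal change of the Riemannian metric, and one non-hyperbolic closed geodesic can replace integrability. Consequently, metrics of positive Liouville entropy are $C^2$-dense on every closed surface, and they accumulate in $C^\infty$ on all flat tori and round spheres of dimension at least two. We also obtain entropy bounded below by a power of the size of the Hamiltonian perturbation.

## 1. Introduction

### 1.1. Previous results

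Berger and Turaev [BT] proved Herman's conjecture: the identity of the disc is a $C^\infty$-limit of area-preserving maps with positive metric entropy. Burago, Chen and Ivanov [BCI] proved that an integrable Hamiltonian can be $C^\infty$-perturbed, near any Liouville torus, to have positive metric entropy. Their flow is *entropy non-expansive*: positive entropy is generated in arbitrarily thin neighbourhoods of one orbit. Their method realizes, as return maps, symplectomorphisms sufficiently close to the identity. Three questions remain.

**Which dynamics can occur?** Renormalized iterates of near-identity symplectic maps approximate arbitrary dynamics [T, GST]. Fayad and Saprykina [FS] realized volume-preserving maps of the $d$-ball exactly, by perturbations small in $C^d$. Berger, Gourmelon and Helfter [BGH] obtained exact realization by $C^\infty$-small perturbations that need not preserve volume. The conservative or symplectic version is stated as open in [BT, §1.4] and after Theorem A of [BGH].

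**Can the perturbation of a geodesic flow be Riemannian?** This is Problem 1 of [BCI]. For integrable surfaces it is also a problem of Berger, quoted in [LLUZ]. Finsler perturbations were constructed in [BI, C, Kl]. Liu, Liu, Ures and Zhang [LLUZ] recently settled the case of the round two-sphere, and announced further work on Berger's problem.

**How much entropy can a perturbation of given size create?** This is Problem 2 of [BCI], where a double-exponentially small upper bound is suggested.

### 1.2. Results

All objects are smooth. Let $B_\rho\subset(\mathbb R^{2m},\omega_0)$ be the closed ball of radius $\rho$ about $0$, and put $B=B_1$. We write $\|\cdot\|_r$ for the $C^r$ norm and $\phi_K$ for the time-one map of a Hamiltonian $K$.

Let $F$ be a symplectomorphism of $B$. A symplectic map $G$ **contains $F$ with scale $c>0$** if there are an embedding $\psi$ of $B$ and an integer $T\ge1$ such that
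$$\psi^*\omega=c\,\omega_0,\qquad G^T\psi=\psi F,\qquad G^j\psi(B)\cap\psi(B)=\emptyset\quad(0<j<T).$$
A Hamiltonian flow contains $F$ on an energy level if that level has a transversal $\psi(B)$, with $\psi^*\omega=c\,\omega_0$, whose first return time is smooth and whose first return map is $\psi F\psi^{-1}$. We call $\psi(B)$ a *copy* of $F$.

**Theorem A.** *For $m\ge1$ and $r\ge2$ there is $a_1=a_1(m,r)$ with the following property. For every symplectomorphism $F$ of $B$ and all sufficiently small $\varepsilon>0$, there is $K\in C_c^\infty((0,1)\times\operatorname{int}B)$ such that $\|K\|_r\le\varepsilon$ and $\phi_K:B\to B$ contains $F$ with scale at least $\varepsilon^{a_1}$.*

A *Liouville torus* of $H$ is a torus $\{p=0\}$ in local action-angle coordinates $(q,p)$ in which $H=H(p)$.

**Theorem B.** *Let $\mathcal T$ be a Liouville torus of a Hamiltonian $H$ with $n\ge2$ degrees of freedom.*

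1. *Let $F_1,F_2,\dots$ be any symplectomorphisms of $B\subset\mathbb R^{2n-2}$. There is an arbitrarily $C^\infty$-small perturbation of $H$, supported arbitrarily near $\mathcal T$, whose flow contains every $F_i$ on every energy level in an interval about $H(\mathcal T)$. On each such level the orbits of the copies converge to a periodic orbit as $i\to\infty$.*
2. *In particular, each such level can be made to have invariant open subsets, arbitrarily near a periodic orbit, on which the flow is ergodic, has a Bernoulli return map, and has $2n-2$ nonzero Lyapunov exponents. This flow has positive metric entropy and is entropy non-expansive.*
3. *Suppose $\mathcal T$ is periodic and isoenergetically nondegenerate. For each $r\ge2$ and all small $\varepsilon$, some perturbation of $C^r$ size at most $\varepsilon$ has metric entropy at least $\varepsilon^{a_2}$ on a fixed compact invariant neighbourhood of $\mathcal T$. Here $a_2=a_2(n,r)$.*

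**Theorem C.** *Let $(\Sigma,g)$ be a closed Riemannian surface which has a non-hyperbolic closed geodesic, or a Liouville torus in its unit cotangent bundle. Let $F_1,F_2,\dots$ be any symplectomorphisms of the closed disc. There are arbitrarily $C^\infty$-small functions $u$ such that the geodesic flow of $e^{2u}g$ contains every $F_i$, and the orbits of the copies converge to a periodic orbit. In particular, this flow can be made entropy non-expansive, with positive Liouville entropy.*

**Corollary D.** *Riemannian metrics with positive Liouville entropy*

1. *are $C^2$-dense among all metrics on any closed surface;*
2. *accumulate in $C^\infty$ on every metric on $S^2$ with curvature in $(1/4,1]$;*
3. *accumulate in $C^\infty$ on every flat torus and every round sphere of dimension $n\ge2$.*

Theorem A solves the symplectic renormalization problem. Theorem B contains the main theorem of [BCI]. Its last part rules out any upper bound on the entropy that decays faster than every power of a $C^r$ norm. Theorem C solves Problem 1 of [BCI] for all integrable surfaces. In dimension at least three we settle that problem only for the metrics in Corollary D(3).

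The proofs do not rely on the theorems of [BT], [BCI] or [LLUZ]. Our source of entropy is Katok's theorem [Ka]: the closed disc has a smooth symplectomorphism which is Bernoulli and has nonzero Lyapunov exponents. Thus Section 2 also gives a short new proof of Herman's conjecture.

### 1.3. Two standard tools

We use $z=(x,y)$, $\omega_0=\sum dx_i\wedge dy_i$ and $X_K=\mathsf J\nabla K=(\partial_yK,-\partial_xK)$.

*Variation of a flow.* If $h_\varepsilon(t,z)$ has flow $\Phi_t$, then
$$\partial_\varepsilon\Phi_T=D\Phi_T\cdot X_k,\qquad k(z)=\int_0^T(\partial_\varepsilon h_\varepsilon)(t,\Phi_tz)\,dt.\tag{1}$$

*Generating functions.* A symplectic map $G(x,y)=(X,Y)$ that is $C^1$-close to the identity on a ball is described, on a slightly smaller ball, by a function $S$:
$$X=x+\partial_2S(x,Y),\qquad y=Y+\partial_1S(x,Y).\tag{2}$$
The same holds for exact maps of an annulus. When small, $\|dS\|_k$ and $\|G-\mathrm{id}\|_k$ are comparable. Fixed points of $G$ are critical points of $S$. In dimension two, at such a point,
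$$2-\operatorname{tr}DG=\frac{\det D^2S}{1+\partial_1\partial_2S}.\tag{3}$$
Since the trace is near $2$, **a local extremum of $S$ is a non-hyperbolic fixed point of $G$.**

## 2. Proof of Theorem A

We approximate $F$ by a product of standard-like maps and realize that product by renormalization. This strategy is due to Turaev [T]. The new point is quantitative. The approximation error can be made smaller than any prescribed power of the number of factors, while the realization costs a fixed power. The error can therefore be removed by one more small perturbation.

For $U\in C^\infty(\mathbb R^m)$ put
$$\mathsf V_U(x,y)=(x,\,y+\nabla U(x)),\qquad \mathsf E_U(x,y)=(x+y+\nabla U(x),\,y+\nabla U(x)).$$

**Lemma 2.1.** *Every symplectomorphism $F$ of $B$ has a symplectic extension to $\mathbb R^{2m}$ with the following property. For each integer $s\ge1$ there are constants $R\ge2$, $C$, $C_k$ such that for every integer $N\ge1$ there are functions $U_0,\dots,U_{M-1}$, with $1\le M\le CN^{2m+1}$, whose products $\Pi_j=\mathsf E_{U_{j-1}}\cdots\mathsf E_{U_0}$ satisfy, for all $j$ and $k$,*
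$$\Pi_j(B_2)\subset B_R,\qquad \|U_j\|_{C^k(|x|\le2R)}\le C_k,\qquad \|\Pi_M^{-1}F-\mathrm{id}\|_{C^k(B_2)}\le C_kN^{-s}.$$

*Proof.* **Extension.** The embeddings $(F(tz)-F(0))/t$ join $DF(0)$ to $F-F(0)$, and $\mathrm{Sp}(2m,\mathbb R)$ is connected. So the inclusion of $B$ is joined to $F$ by a path of symplectic embeddings. Extend its generating Hamiltonian with compact support, and then periodize it with respect to a sufficiently coarse lattice $\Gamma$. This extends $F$ to the time-one map of a $\Gamma$-periodic Hamiltonian.

Let $\mathcal G$ consist of the symplectomorphisms $\mathrm{id}+v$ with $v$ periodic and of mean zero. Since they preserve volume on $\mathbb R^{2m}/\Gamma$, these maps form a group, which contains the flows of periodic Hamiltonians.

In this proof, $O(\delta)$ denotes a periodic function with $C^k$ norm at most $C_k\delta$ for *every* $k$, with constants independent of $N$.

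**A composition estimate.** If $\delta\le1$ and $\sum_i\|v_i\|_k\le C_k\delta$ for every $k$, then, uniformly in $l$,
$$(\mathrm{id}+v_l)\circ\dots\circ(\mathrm{id}+v_1)=\mathrm{id}+\sum_iv_i+O(\delta^2).\tag{4}$$
Indeed, the partial products $\mathrm{id}+w_i$ satisfy $w_i=w_{i-1}+v_i\circ(\mathrm{id}+w_{i-1})$. The chain rule, induction on $k$ and the discrete Gronwall inequality give $w_i=O(\delta)$. Hence
$$\|v_i\circ(\mathrm{id}+w_{i-1})-v_i\|_k\le C_k'\delta\|v_i\|_{k+1},$$
and summation gives (4).

**Gaining a factor $N$.** Let $S_\nu(z)=\operatorname{Re}(ce^{i\nu\cdot z})$ be a real Fourier mode. Its flow preserves $\nu\cdot z$, so its time-$(\pm1)$ maps are exactly $\mathrm{id}\pm X_{S_\nu}$. Call these maps *waves*.

Suppose $G=\mathrm{id}+v\in\mathcal G$, with $v=O(\delta)$ and $\delta\le1/N$. The identity $G^*\omega_0=\omega_0$ gives $d\iota_v\omega_0=O(\delta^2)$. Since $v$ has mean zero, the Hodge decomposition on the torus gives
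$$v=X_S+O(\delta^2),\qquad S=O(\delta).$$
The Fourier modes of $S$ satisfy
$$\sum_\nu\|S_\nu\|_k\le C_k\delta,\qquad \sum_{|\nu|>N}\|S_\nu\|_k\le C_k\delta/N.$$
Let $W$ be the product, in any order, of the waves $\mathrm{id}+X_{S_\nu}$ with $|\nu|\le N$. It has at most $CN^{2m}$ factors. By (4),
$$W^{-1}G=\mathrm{id}+O(\delta/N),$$
and this map is again in $\mathcal G$.

**Iteration.** Subdivide the Hamiltonian isotopy to write $F=G_N\cdots G_1$, with $G_i=\mathrm{id}+O(1/N)$ in $\mathcal G$. Applying the previous step $s$ times gives
$$G_i=W_{i,1}\cdots W_{i,s}\,e_i,\qquad e_i=\mathrm{id}+O(N^{-s-1}).$$
Let $\Pi$ be the resulting expression for $F$ with all $e_i$ deleted. It is a product of at most $CN^{2m+1}$ waves.

For each $k$, the $C^k$ norms of the displacements of all the waves and all the $e_i$ have a sum bounded independently of $N$. By (4), all subproducts, and also $\Pi^{-1}$, are $\mathrm{id}+O(1)$. Deleting the $e_i$ one at a time therefore gives $F-\Pi=O(N^{-s})$. Hence $\Pi^{-1}F=\mathrm{id}+O(N^{-s})$.

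**Conversion to the maps $\mathsf E_U$.** Each wave equals $Q^{-1}\mathsf V_UQ$, where $Q$ is unitary and $U$ is uniformly bounded in every $C^k$. For $U_*=-|x|^2/2$ one has $\mathsf E_{U_*}^6=\mathrm{id}$, and
$$\mathsf V_U=\mathsf E_{U_*}^5\mathsf E_{U+U_*},\qquad \mathsf E_0^{-1}=\mathsf V_{U_*}\mathsf E_{U_*}^5,\qquad \mathsf V_{U_*}\mathsf E_0\mathsf V_{U_*}=\mathsf J.$$
So the products of maps $\mathsf E_U$ with $U$ a quadratic form constitute a group. This group contains $\mathsf J$ and all linear shears $\mathsf V_U$, hence is $\mathrm{Sp}(2m,\mathbb R)$.

The products of at most $l$ such factors, with coefficients bounded by $l$, form a compact set. By Baire's theorem one of these sets has interior, and finitely many of its translates cover the unitary group. Thus every wave is a product of a bounded number of maps $\mathsf E_U$, with $U$ uniformly bounded in every $C^k$ on bounded sets. Substituting these products into $\Pi$ proves the lemma. ∎

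*Proof of Theorem A.* Apply the lemma with
$$s=(2m+2)r(r+2)+1$$
and $N$ large. Constants below do not depend on $N$. Put
$$\tau=\frac1N,\qquad \mu=\frac{\tau}{200RM},\qquad \Lambda=\lceil\mu^{-r-1}\rceil.$$
Then $\mu^{-1}\le CN^{2m+2}$. We work on $\mathbb T^m\times(-3,3)^m$, where $\mathbb T=\mathbb R/\mathbb Z$. This product of annuli has a fixed embedding in $\operatorname{int}B$ that multiplies the symplectic form by a positive constant.

**Step 1: a long return time.** Fix $b:\mathbb T\to[0,1]$ equal to $1$ on $[-1/8,1/8]$ and to $0$ on $[1/4,3/4]$. Choose $\eta\in(0,1]$ so that $v=\eta+(1-\eta)b$ satisfies $\int_0^1dx/v=\Lambda$. Then $\Lambda\eta\ge1/2$. Introduce coordinates
$$\theta_i=\int_0^{x_i}\frac{dx}{v}\in\mathbb R/\Lambda\mathbb Z,\qquad Y_i=\Lambda v(x_i)y_i.$$
We have $|y|\le2|Y|$. On $Z=\{|\theta|<\tau/10\}$ we have $(\theta,Y)=(x,\Lambda y)$.

The Hamiltonian
$$h=\sum_i\Big(v(x_i)y_i+\tfrac12v(x_i)^2y_i^2\Big)$$
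is bounded in $C^r$ independently of $N$. Its equations are $\dot\theta_i=1+Y_i/\Lambda$ and $\dot Y_i=0$.

For $U$ supported in $\{|x|<\tau/10\}$, consider
$$G_0=\phi_{\tau h}\circ\phi_{-U/\Lambda}.$$
Cut off both Hamiltonians by a fixed function of $y$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. This does not affect the orbits considered below.

Suppose that $\theta$, $Y$ and $Y'=Y+\nabla U(\theta)$ all have norm less than $\tau/10$. By induction on $j$,
$$G_0^j(\theta,Y)=\Big(\theta+j\tau(1,\dots,1)+\frac{j\tau}{\Lambda}Y',\ Y'\Big),\qquad 1\le j\le N\Lambda.$$
Indeed, for $0<j<N\Lambda$ the first angle lies in $(0.8\tau,\Lambda-0.8\tau)$. The point is then outside $Z$, so $U$ does not act on it. In particular,
$$G_0^{N\Lambda}(\theta,Y)=\mathsf E_U(\theta,Y).\tag{5}$$

**Step 2: storing all factors in one function.** For $0\le j<M$ put $c_j=(j\tau/(40M),0,\dots,0)$. With indices modulo $M$, put $d_j=c_j-c_{j-1}$. In the coordinates $(\theta,Y)$ define
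$$\psi_j(z)=(c_j,d_j)+\mu z.$$
The balls $|x-c_j|\le2R\mu$ are disjoint and lie in $\{|x|<\tau/10\}$. Fix $\chi$ supported in $\{|\xi|<2R\}$ and equal to $1$ near $\{|\xi|\le R\}$. On these balls set
$$U(c_j+\mu\xi)=\chi(\xi)\big(\mu(d_{j+1}-d_j)\cdot\xi+\mu^2U_j(\xi)\big),$$
and set $U=0$ elsewhere. Then
$$\|U/\Lambda\|_r\le C\mu^{-r}/\Lambda\le C/N.$$

Direct substitution gives $\mathsf E_U\psi_j=\psi_{j+1}\mathsf E_{U_j}$ on $B_R$. On each $\psi_j(B_R)$ we have $|\theta|,|Y|<\tau/10$. So (5) applies successively, and with $T=MN\Lambda$ we get
$$G_0^T\psi_0=\psi_0\Pi_M\quad\text{on }B_2.\tag{6}$$
Each intermediate iterate of $\psi_0(B_2)$ lies outside $Z$ or in some $\psi_j(B_R)$ with $0<j<M$. Hence it misses $\psi_0(B_2)$.

**Step 3: removing the error.** Cut off the generating function of $\Pi_M^{-1}F$ outside $B_{3/2}$, and multiply it by a function of time going from $0$ to $1$. The resulting isotopy has a Hamiltonian $k$, supported in $(0,1)\times\operatorname{int}B_2$, with
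$$\phi_k=\Pi_M^{-1}F\ \text{ on }B,\qquad \|k\|_r\le CN^{-s}.$$
In the original coordinates, $\psi_0$ is affine. It multiplies $x$ by $\mu$ and $y$ by $\mu/\Lambda$. The transported Hamiltonian $k'=(\mu^2/\Lambda)\,k\circ\psi_0^{-1}$ therefore satisfies
$$\|k'\|_r\le C(\Lambda/\mu)^rN^{-s}\le CN^{(2m+2)r(r+2)-s}=C/N.$$

Let $G=G_0\phi_{k'}$. Along an orbit starting in $\psi_0(B)$, the map $\phi_{k'}$ acts only at the first of the $T$ steps. By (6), $G^T\psi_0=\psi_0F$ on $B$. So $G$ contains $F$ with scale
$$\mu^2/\Lambda\ge C^{-1}N^{-(2m+2)(r+3)}.$$
Concatenating $k'$, $-U/\Lambda$ and $\tau h$ in time gives $G=\phi_K$ with $\|K\|_r\le C/N$. Take $N=\lceil C/\varepsilon\rceil$ and $a_1=(2m+2)(r+3)+1$. ∎

## 3. Proof of Theorem B

We insert Theorem A into a ball of periodic points, created as in [BCI].

**Proposition 3.1.** *Let $A(x,y)=\frac12\sum\sigma_iy_i^2$, with $\sigma_i=\pm1$. Let $O$ be an open ball about $0$ in $\mathbb R^{2m}$, let $r\ge2$, and let $F_1,F_2,\dots$ be symplectomorphisms of $B$. For all small $\varepsilon$ there is $\beta\in C_c^\infty(\mathbb T\times O)$ such that $\|\beta\|_r\le\varepsilon$ and $\phi_{A+\beta}$ contains every $F_i$. The trajectories of the copies stay in $O$ and converge to a periodic trajectory. The scale of $F_1$ is at least $\varepsilon^{a_3(m,r)}$.*

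*Proof.* Fix $\chi\in C_c^\infty(O)$ equal to $1$ on some $B_\delta$. For a large integer $N$ put $\nu=2\pi/N$ and
$$A_\nu=A+\tfrac12\nu^2\chi\sum\sigma_ix_i^2.$$
On the invariant ellipsoid $\nu^2|x|^2+|y|^2<\nu^2\delta^2$, the flow $L_t$ of $A_\nu$ is linear. It rotates each coordinate $\nu x_j+iy_j$ with angular speed $\nu$, so $L_N=\mathrm{id}$. For $|t|\le1$, the matrices $L_t$ and their time derivatives are bounded independently of $N$.

Let $D$ be the ball of radius $\delta\nu^2/10$ about the point $z_*$ with $x=(\delta/2,0,\dots,0)$ and $y=0$. In the coordinates $\nu x+iy$, the points $L_jz_*$, $0\le j<N$, are at least $\delta\nu^2/\pi$ apart. Hence the sets $L_jD$, $0\le j<N$, are disjoint.

Choose disjoint balls $D_i\subset D$ converging to $z_*$, with the radius of $D_1$ a fixed fraction of that of $D$. Theorem A, rescaled, gives $K_i$ supported in $(0,1)\times\operatorname{int}D_i$ such that $\|K_i\|_{r+i}\le2^{-i}/N$ and $\phi_{K_i}|_{D_i}$ contains $F_i$. The sum $K=\sum K_i$ is smooth and flat at $t=0,1$. Define
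$$A+\beta_t=A_\nu+K_t\circ L_{-t}\qquad(0\le t\le1),$$
and extend periodically. Then $\|\beta\|_r\le C/N$.

On the ellipsoid the time-one map is $L_1\phi_K$, whose first return map to $D$ is $\phi_K$. A trajectory starting in $D_i$ lies in $L_tD_i$ at time $t$, which gives the convergence.

Finally, $D_1$ has radius comparable to $N^{-2}$. So for $F_1$ Theorem A is needed only with accuracy a fixed power of $1/N$, and the scale is at least a fixed power of $1/N$. Take $N=\lceil C/\varepsilon\rceil$. ∎

*Proof of Theorem B.* Write $p=(\bar p,p_n)$, $q=(\bar q,q_n)$, $m=n-1$ and $h_0=H(\mathcal T)$.

Adding a small cut-off linear function of $p$ makes $dH(0)$ nonzero and rational. After an integral linear change of coordinates, $\partial_{\bar p}H(0)=0$ and $\partial_{p_n}H(0)>0$. Adding a small cut-off quadratic form makes $\partial^2_{\bar p}H(0)$ invertible. Under the hypothesis of (3), neither addition is needed.

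Near $\mathcal T$, the level $H=h$ is a graph $p_n=-f(h,\bar p)$, with $\partial_hf<0$. The function $f(h_0,\cdot)$ has a nondegenerate critical point at $0$. The Morse lemma with parameters gives coordinates $y=y(h,\bar p)$ in which
$$f=f_0(h)+\tfrac12\sum\sigma_iy_i^2.$$
For $\bar q$ near $0$ put $x=(\partial_{\bar p}y)^{-\top}\bar q$. Then $z_h=(x,y)$ is a smooth family of symplectic charts. For $h$ near $h_0$, their images contain a fixed small ball $O$.

Let $\chi(h)$ have small support and equal $1$ near $h_0$. With $\beta$ from Proposition 3.1, put
$$\tilde f(h,t,\bar q,\bar p)=f(h,\bar p)+\chi(h)\beta(t,z_h(\bar q,\bar p)).$$
Define $\tilde H$ by the equation
$$p_n+\tilde f(\tilde H,q_n,\bar q,\bar p)=0.$$
By the implicit function theorem, $\tilde H$ is smooth and $\|\tilde H-H\|_r\le C\|\beta\|_r$. Also $\tilde H=H$ outside a neighbourhood of $\mathcal T$, which is as small as we wish.

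On $\tilde H=h$, the orbits parametrized by $t=q_n$ solve Hamilton's equations for $\tilde f(h,\cdot)$. When $\chi(h)=1$, these are the equations of $A+\beta$ in the chart $z_h$. As $r$ is arbitrary, (1) follows.

For (2), extend Katok's map to a compactly supported Hamiltonian diffeomorphism of the plane, as at the start of the proof of Lemma 2.1. Take its $m$-fold product, cut off the Hamiltonian outside a large invariant polydisc, and rescale. The result is a symplectomorphism $F_*$ of $B$. It has an invariant open polydisc on which it is Bernoulli, with $2m$ nonzero exponents. Take all $F_i=F_*$ and saturate the copies of this polydisc by the flow.

In flow-box coordinates, symplectic volume is the product of energy, time and the symplectic volume of the transversal. By Abramov's formula, copies of $F_*$ of scale $c$, over a fixed energy interval, contribute a fixed positive multiple of $c^m$ to the entropy. This completes (2). The scale bound in Proposition 3.1 gives (3). ∎

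## 4. Realizing Poincaré maps by conformal changes

Let $\gamma$ be a prime closed geodesic of length $L$ on $(\Sigma,g)$. It has finitely many self-intersections. Call a time $t$ *free* if $\gamma(t)$ is not one of them, and choose the origin of time to be free.

In Fermi coordinates $(t,x)\in[0,L]\times(-x_0,x_0)$,
$$g=\alpha^2dt^2+dx^2,\qquad \alpha=1-\tfrac12\kappa(t)x^2+O(x^3),$$
where $\kappa$ is the curvature along $\gamma$. Fix a compact set $J_0\subset(0,L)$ of free times. For small $x_0$, every function $V(t,x)$ supported in $J_0\times[-x_0/2,x_0/2]$ is the pull-back of a function on $\Sigma$, which we take to vanish off the strip.

The geodesics of $(1-2V)g$ near $\gamma$, parametrized by $t$, are the trajectories of
$$h_V=-\alpha\sqrt{1-2V-y^2}.$$
Write $\Phi^V_t$ for this flow. The Poincaré map is $P_V=\pm\Phi_L^V$, with the minus sign when $\gamma$ is one-sided. By (1), its derivative with respect to $V$ in the direction $W$ is $DP_V\cdot X_{I_VW}$, where
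$$I_VW(z)=\int_0^L\frac{\alpha W}{\sqrt{1-2V-y^2}}\,(t,\Phi_t^Vz)\,dt.\tag{7}$$

Let $\ell_t\cdot z$ be the $x$-component of $D\Phi_t^0(0)z$. Then $\ell''+\kappa\ell=0$ and $\det(\ell,\ell')=1$. Thus the line $[\ell_t]\in\mathbb{RP}^1$ turns strictly monotonically. Two distinct times give the same line exactly when they are conjugate.

Call $\gamma$ **flexible** if every line is $[\ell_t]$ for some free $t\in(0,L)$.

**Proposition 4.1.** *If $\gamma$ is flexible, there is $\rho>0$ with the following property. For every symplectomorphism $G$ compactly supported in $\operatorname{int}B_\rho$ and sufficiently $C^\infty$-close to the identity, there is $V$ with $P_V=P_0G$ on $B_\rho$. Moreover, $V\to0$ in $C^\infty$ as $G\to\mathrm{id}$.*

For a great circle of the round sphere, such a statement is proved in [LLUZ], also by inverting a Radon transform and applying the Nash–Moser theorem.

We use the following results of Hamilton [H].

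- Products, derivatives, compositions, and inversion near a fixed diffeomorphism are smooth tame operations (§II.2).
- If a smooth tame family of linear maps has a continuous tame family of inverses, then the latter is smooth tame (Theorem II.3.1.1).
- A smooth tame map between tame Fréchet spaces, whose derivative has a smooth tame family of right inverses on an open set, has a smooth local right inverse near each point of that set (Theorem III.1.1.3).

By flexibility there are finitely many compact intervals $J_i\subset(0,L)$, $i\ge1$, of free times such that $t\mapsto[\ell_t]$ embeds each $J_i$, and the images of their interiors cover $\mathbb{RP}^1$. Let $J$ be their union. The next lemma is a tame form of filtered backprojection; compare [Be].

**Lemma 4.2.** *For $(\varphi,w)$ near $(\ell_t\cdot z,1)$ in $C^\infty([0,L]\times B_4)^2$, put*
$$IW(z)=\int_0^Lw(t,z)\,W(t,\varphi(t,z))\,dt.$$
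*For every $f\in C^\infty(B_3)$, the equation $IW=f$ on $B_3$ has a solution that is linear in $f$ and smooth tame in $(\varphi,w,f)$. It is supported in $J\times[-C,C]$, with $C$ fixed.*

*Proof.* Pull back a partition of unity on $\mathbb{RP}^1$ to functions $c_i\in C_c^\infty(\operatorname{int}J_i)$. Then $c=\sum c_i$ satisfies $\sum_{t:[\ell_t]=[\xi]}c(t)=1$ for all $\xi\ne0$.

Choose $\chi\in C_c^\infty(\operatorname{int}B_4)$ equal to $1$ on $B_3$. Choose $\chi_1\in C_c^\infty(\mathbb R)$ equal to $1$ on the ranges of all $\varphi$ under consideration. For $f$ supported in $B_4$ define the real function
$$\mathcal Bf(t,x)=\frac{c(t)\chi_1(x)}{4\pi^2}\int_{\mathbb R}\Big(\int e^{i\sigma(x-\varphi(t,z'))}\chi(z')f(z')\,dz'\Big)|\sigma|\,d\sigma.$$
Since $\nabla_z\varphi\ne0$, each integration by parts in $z'$ gains a factor $\sigma^{-1}$. Together with the interpolation inequalities, this gives
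$$\|\mathcal Bf\|_k\le C_k\big(\|f\|_{k+3}+\|\varphi\|_{k+4}\|f\|_0\big).$$
Differentiating with respect to $\varphi$ only inserts factors $-i\sigma\dot\varphi$, and the same argument applies. Thus $\mathcal B$ is smooth tame.

Write
$$\varphi(t,z)-\varphi(t,z')=\lambda\cdot(z-z'),\qquad \lambda=\int_0^1\nabla_z\varphi(t,z'+s(z-z'))\,ds.$$
The function $\lambda(t,z,z')$ is close to $\ell_t$. So $(t,\sigma)\mapsto\xi=\sigma\lambda$ embeds each $J_i\times(\mathbb R\setminus0)$, with Jacobian $|\sigma|\det(\lambda,\partial_t\lambda)$. Changing variables gives
$$\chi\,I\mathcal Bf=\chi^2f+\mathcal Ef,\qquad \mathcal Ef(z)=\frac1{4\pi^2}\iint e^{i\xi\cdot(z-z')}b(z,z',[\xi])f(z')\,dz'd\xi,\tag{8}$$
where
$$b=\chi(z)\chi(z')\Bigg(\sum_i\ \sum_{t\in J_i:\,[\lambda]=[\xi]}\frac{c_i(t)w(t,z)}{\det(\lambda,\partial_t\lambda)}-1\Bigg).$$
To justify the change of variables, insert $e^{-\delta|\sigma\lambda|^2}$ and let $\delta\to0$. Integration by parts in $z'$ gives bounds uniform in $\delta$.

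Each inner sum has at most one term, and $c_i$ vanishes near the ends of $J_i$. Hence $b$ is smooth on $\mathbb R^4\times\mathbb{RP}^1$ and is a smooth tame function of $(\varphi,w)$. It vanishes when $(\varphi,w)=(\ell_t\cdot z,1)$.

Write $b=\int\hat b(\eta,\eta',[\xi])e^{i(\eta\cdot z+\eta'\cdot z')}d\eta\,d\eta'$, and put $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. Then $|\hat b|\le C_k\|b\|_k\langle(\eta,\eta')\rangle^{-k}$, and
$$\widehat{\mathcal Ef}(\zeta)=\int\hat b(\eta,\eta',[\zeta-\eta])\,\hat f(\zeta-\eta-\eta')\,d\eta\,d\eta'.$$
Use Minkowski's inequality and the bound $\langle\zeta\rangle^k\le2\langle\zeta-\vartheta\rangle^k+C_k\langle\vartheta\rangle^k$ with $\vartheta=\eta+\eta'$. We obtain
$$\|\mathcal Ef\|_{H^k}\le C\|b\|_5\|f\|_{H^k}+C_k\|b\|_{k+5}\|f\|_{L^2}.$$
Here $C$ does not depend on $k$, and the second term can be omitted when $k=0$.

Restrict $(\varphi,w)$ so that $C\|b\|_5<1/2$. By induction,
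$$\|\mathcal E^jf\|_{H^k}\le2^{-j}\|f\|_{H^k}+j2^{1-j}C_k\|b\|_{k+5}\|f\|_{L^2}.$$
So the Neumann series defines a continuous tame inverse of $1+\mathcal E$ on smooth functions supported in $B_4$. This inverse is therefore smooth tame.

Extend $f\in C^\infty(B_3)$ to $\tilde f$ supported in $B_4$, using a fixed Seeley extension operator. By (8), $W=\mathcal B(1+\mathcal E)^{-1}\tilde f$ satisfies $IW=f$ on $B_3$. ∎

*Proof of Proposition 4.1.* Take $J_0$ to be a neighbourhood of $J$. Write $V=\chi_0v$ with $v\in C^\infty(\Sigma)$, where $\chi_0$ is supported in $J_0\times[-x_0/2,x_0/2]$ and equals $1$ on $J\times[-x_0/4,x_0/4]$.

The flow $\Phi^V$ depends smooth tamely on small $v$. Indeed, differentiating the differential equation and applying Gronwall's inequality and interpolation gives $\|\Phi^V\|_k\le C_k(1+\|v\|_{k+1})$. Formula (1) then expresses all derivatives with respect to $v$, inductively, through tame operations.

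Rescale $z$ and $x$ by $\rho$. Then (7) takes the form of Lemma 4.2, with
$$\varphi(t,z)=\rho^{-1}x(\Phi_t^V(\rho z)).$$
For $V=0$ and $\rho\to0$, this function and the weight tend to $\ell_t\cdot z$ and $1$ in $C^\infty$. Fix $\rho$ small. For all $v$ near $0$, the operator $I_V$ then has a smooth tame right inverse on $B_{3\rho}$, with values supported where $\chi_0=1$.

Let $\mathcal S(v)$ be the generating function (2) of $G_V=P_0^{-1}P_V$, restricted to $B_{2\rho}$ and normalized to vanish at $0$. This defines a smooth tame map, near $v=0$, between the tame spaces $C^\infty(\Sigma)$ and $\{S\in C^\infty(B_{2\rho}):S(0)=0\}$.

Write $G_V(x,y)=(X,Y)$ and $\Theta_V(x,y)=(x,Y)$. Differentiating (2) in the direction $\dot v$ gives
$$d(\dot S\circ\Theta_V)=\dot X\,dY-\dot Y\,dX=d\,I_V(\chi_0\dot v).$$
Hence $D\mathcal S(v)\dot v=I_V(\chi_0\dot v)\circ\Theta_V^{-1}$, up to the normalizing constant.

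Given $f$ in the target space, take its Seeley extension $\tilde f$ and solve $I_VW=\tilde f\circ\Theta_V$ on $B_{3\rho}$. Then $\dot v=W$ satisfies $D\mathcal S(v)\dot v=f$. This is a smooth tame family of right inverses.

By the Nash–Moser theorem, $\mathcal S$ has a continuous right inverse near $0$ that sends $0$ to $0$. Apply it to the normalized generating function of $G$. The resulting $G_V$ equals $G$ on $B_\rho$. ∎

## 5. Finding a flexible geodesic

A closed geodesic need not be flexible; on a flat torus none is. In this section a *perturbation* means an arbitrarily $C^\infty$-small conformal change. A closed geodesic is non-hyperbolic if its linear Poincaré map has $|\operatorname{tr}|\le2$, and *elliptic* if $|\operatorname{tr}|<2$.

**Lemma 5.1.** *If the unit cotangent bundle contains a Liouville torus, then some perturbation has a non-hyperbolic closed geodesic.*

*Proof.* Let $H=|p|_g$, and let $\pi:T^*\Sigma\to\Sigma$ be the projection. Choose angles $(x,t)\in\mathbb T^2$ and actions $(y,p_t)$ with $\partial_{p_t}H>0$. The unit level is $p_t=-f(y)$, and it is foliated by tori $\mathcal T_y$, $|y|\le\delta$. The return map to $t=0$ is $(x,y)\mapsto(x+f'(y),y)$.

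If $f'$ takes a rational value, there is already a closed geodesic of trace $2$. Otherwise $f'$ is an irrational constant $\vartheta$.

Let $\mu_y$ be the projection to $\Sigma$ of the measure $dx\,dt/\partial_{p_t}H$ on $\mathcal T_y$. We claim that
$$\bar k(y)=\int u\,d\mu_y$$
is not affine in $y$ for some $u\in C^\infty(\Sigma)$.

Suppose it is always affine. Then $\mu_0=\frac1{2\delta}\int_{-\delta}^\delta\mu_y\,dy$. The integral is the projection of a restriction of Liouville measure, so $\mu_0$ is bounded by a multiple of area. It follows that $\pi|_{\mathcal T_0}$ has no critical point, since a disc of radius $\rho$ about a critical point would have an image of area $O(\rho^3)$.

Now take a geodesic in $\mathcal T_0$. Its normal Jacobi fields are the normal components of the projections of constant combinations of $\partial_x$ and $\partial_y$, because $f'$ is constant. They are therefore all bounded. The field $j$ coming from $\partial_x$ is also bounded away from zero, since $\pi|_{\mathcal T_0}$ is an immersion. But then $j(s)\int_0^sj^{-2}$ is an unbounded normal Jacobi field. This contradiction proves the claim.

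Fix such a $u$, and choose $y_0$ with $\bar k'(y_0)\ne0$ and $\bar k''(y_0)\ne0$. The unit level of $e^{-2\varepsilon u}g$ is $H=e^{-\varepsilon u}$. Its orbits, parametrized by $t$, have the Hamiltonian
$$\vartheta y+\varepsilon k(t,x,y)+O(\varepsilon^2),\qquad k=\frac{u\circ\pi}{\partial_{p_t}H}.$$
The mean of $k$ over $(x,t)$ is $\bar k(y)$.

Choose integers $p,q$ with $q\to\infty$ and $q\vartheta-p\to0$. Define $\varepsilon\ne0$ by $q\varepsilon\bar k'(y_0)=p-q\vartheta$, so that $q\varepsilon\to0$. In the moving coordinate $x'=x-pt/q$ the Hamiltonian is
$$\varepsilon\big(k(t,x'+pt/q,y)-\bar k'(y_0)y\big)+O(\varepsilon^2).$$
Its time-$q$ map is the $q$-th iterate of the return map. It is exact, and $O(q\varepsilon)$-close to the identity in $C^2$. Up to a constant and an error $O((q\varepsilon)^2)$, its generating function is the time integral of the Hamiltonian.

Closed lines of slope $p/q$ equidistribute in $\mathbb T^2$ as $p/q\to\vartheta$. So this generating function equals
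$$q\varepsilon\big(\bar k(y)-\bar k'(y_0)y+o(1)\big),$$
uniformly on a fixed thin annulus about $y_0$. The function $\bar k(y)-\bar k'(y_0)y$ has a strict local extremum at $y_0$. Hence, for large $q$, the generating function has an extremum in the interior of the annulus. Apply (3). ∎

**Lemma 5.2.** *If $g$ has a non-hyperbolic closed geodesic, then some perturbation has a flexible elliptic closed geodesic whose multipliers are not roots of unity.*

*Proof.* **Step 1: changing the multipliers.** Let $\beta\ge0$ be a nonzero function supported on free times of the geodesic $\gamma$. The perturbation $V=\varepsilon\beta(t)x^2/2$, cut off in $x$, preserves $\gamma$ and replaces $\kappa$ by $\kappa+\varepsilon\beta$. We call it a *quadratic perturbation*. By (7), the linear Poincaré map $\mathsf P_\varepsilon$ satisfies
$$\partial_\varepsilon\mathsf P=\mathsf P\mathsf JQ,\qquad Q=\int\beta\,\ell\ell^\top dt>0.$$

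The symmetric part of $\mathsf P\mathsf J$ has determinant $1-(\operatorname{tr}\mathsf P)^2/4$, and it vanishes only when $\mathsf P=\pm\mathrm{Id}$. So if $\mathsf P\ne\pm\mathrm{Id}$ is non-hyperbolic, this symmetric part is semidefinite and nonzero, and $\partial_\varepsilon\operatorname{tr}\mathsf P\ne0$. If $\mathsf P_0=\pm\mathrm{Id}$, then $\mathsf P_\varepsilon=\pm\exp(\varepsilon\mathsf JQ+O(\varepsilon^2))$ is elliptic for small $\varepsilon\ne0$.

Thus we can make $\gamma$ elliptic and then vary its trace over an interval. Arrange that its multipliers are primitive $q$-th roots of unity, with $q\ge5$ large and with the trace in a fixed compact subset of $(-2,2)$.

Over $q$ periods, $\ell_t$ turns through an angle $l\pi$, where $l$ is a positive integer. We have $\ell_{t+L}=\pm\mathsf P^\top\ell_t$. In a basis where $\mathsf P^\top$ is a rotation, the turning per period is therefore $l\pi/q$, and the multipliers are $\pm e^{\pm il\pi/q}$. They are bounded away from $\pm1$, so $l\ge3$ when $q$ is large.

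**Step 2: a subharmonic geodesic.** Since $q\ge5$, the Poincaré map has the Birkhoff normal form
$$\zeta\mapsto e^{2\pi ip/q}\zeta(1+ib|\zeta|^2)+O(|\zeta|^4).$$
The perturbation $V=\varepsilon\beta(t)x^4$ composes it with $\mathrm{id}+\varepsilon X_k+O(|z|^4)$, where $k(z)=\int\beta(t)(\ell_t\cdot z)^4dt$. This changes $b$ by a nonzero multiple of $\varepsilon$ times the mean of $k$ on an invariant ellipse of $\mathsf P$. That mean is positive, so we may assume $b\ne0$.

Now let $P_\varepsilon$ be the Poincaré maps of a quadratic perturbation of this metric. In the Birkhoff coordinates of $P_0$, let $S_\varepsilon$ generate $P_\varepsilon^q$ near $0$, with $S_\varepsilon(0)=0$. Then $dS_\varepsilon(0)=0$ and
$$S_0=b'|\zeta|^4+O(|\zeta|^5),\qquad D^2S_\varepsilon(0)=\varepsilon\sum_{j=0}^{q-1}(\mathsf P^j)^\top Q\mathsf P^j+O(\varepsilon^2),$$
where $b'\ne0$ and the matrices are expressed in these coordinates.

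Fix a small disc about $0$, and then take $\varepsilon$ small with $\varepsilon b'<0$. The function $S_\varepsilon/b'$ is positive on the boundary of the disc and takes negative values inside. So it has an interior minimum different from $0$. By (3), this is a non-hyperbolic fixed point of $P_\varepsilon^q$. Its minimal period is $q$, because $0$ is a nondegenerate fixed point of $P_0^j$ for $0<j<q$.

We obtain a non-hyperbolic prime closed geodesic, arbitrarily close to $\gamma$ traversed $q$ times. Over one period of this new geodesic, $\ell_t$ turns through more than $2\pi$. Rename it $\gamma$, with a free origin of time, and make it elliptic by Step 1. Every line now occurs as $[\ell_t]$ at least twice in $(0,L)$, and this persists under small quadratic perturbations.

**Step 3: self-intersections.** Choose $\beta\ge0$, supported on free times, that is nonzero somewhere between each two consecutive non-free times. By Sturm comparison, two non-free times in $(0,L)$ that are conjugate for $\kappa$ are not conjugate for $\kappa+\varepsilon\beta$ when $\varepsilon>0$ is small. Non-conjugate pairs remain non-conjugate, and there are finitely many pairs.

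After this perturbation, of any two times giving the same line, at least one is free. So $\gamma$ is flexible. By Step 1 we can choose $\varepsilon$ so that the multipliers are not roots of unity. ∎

## 6. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* By Lemmas 5.1 and 5.2, we may assume that $g$ has a flexible elliptic closed geodesic with irrational rotation number. Let $P_0$ be its Poincaré map, and let $\rho$ be given by Proposition 4.1. Fix any $r$. It suffices to find an arbitrarily $C^r$-small symplectic perturbation of $P_0$, supported in $\operatorname{int}B_\rho$, which contains all the $F_i$, with orbits staying in $B_\rho$ and converging to a periodic orbit.

In suitable local symplectic coordinates, the Birkhoff normal form gives
$$P_0=T\circ G_1,\qquad G_1=\mathrm{id}+O(|z|^{r+1}).$$
Here $T(\theta,I)=(\theta+f'(I),I)$ in symplectic polar coordinates, with $\theta\in\mathbb T$.

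Cut off the generating function of $G_1$ so that it vanishes on $B_\delta$ and is unchanged outside $B_{2\delta}$. This changes $P_0$ by $O(\delta)$ in $C^r$ and makes it equal to $T$ near $0$. By a further small, locally supported change of $f$, we arrange that $f'(I_0)=p/q$ in lowest terms and $f''(I_0)\ne0$, for some small $I_0>0$.

Near $(0,I_0)$ the first return map is $T^q$, which is the time-one map of $qf(I)-pI$. As in Section 3, this Hamiltonian equals $A=\pm y^2/2$, up to a constant, in a symplectic chart. Take the chart small enough to be disjoint from its first $q-1$ images.

Apply Proposition 3.1, with $r+1$ in place of $r$, in a much smaller ball $O$. The map $\phi_A^{-1}\phi_{A+\beta}$ is supported in the chart and is arbitrarily $C^r$-close to the identity. Composing our map with it on the right makes the $q$-th iterate equal to $\phi_{A+\beta}$ on $O$. This is the required perturbation.

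Finally, take every $F_i$ to be Katok's map. By Abramov's formula, the saturation of each copy carries positive Liouville entropy. ∎

*Proof of Corollary D.* (1) Contreras and Mazzucchelli [CM, Theorem A] proved that a $C^2$-dense set of metrics on a closed surface have either an Anosov geodesic flow or a non-hyperbolic closed geodesic. In the first case the Liouville entropy is positive. In the second case apply Theorem C.

(2) Such a metric has a non-hyperbolic closed geodesic, by Ballmann, Thorbergsson and Ziller [BTZ]. Apply Theorem C.

(3) Flat two-tori and the round two-sphere have non-hyperbolic closed geodesics, so Theorem C covers $n=2$. Let $n\ge3$. By Pesin's formula, it suffices to produce a positive Lyapunov exponent on a set of positive measure.

Write $S^n\subset\mathbb R^{n-2}\times\mathbb R^3$, and let $f$ be the norm of the second component. On $\{f>0\}$ the round metric is a warped product $g_1+f^2g_2$, where $g_2$ is the round metric on $S^2$. Choose $g_2'$ close to $g_2$ with positive Liouville entropy. Use the metric
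$$g_1+f^2\big(g_2+\chi(f)(g_2'-g_2)\big),$$
where $\chi=0$ for $f\le1/4$ and $\chi=1$ for $f\ge1/3$. It is smooth on $S^n$ and tends to the round metric as $g_2'\to g_2$.

In $\{f>1/3\}$, the $g_2'$-norm $\lambda$ of the $S^2$-component of momentum is conserved, and $\lambda\le f$ at unit speed. So the open set $\{f>1/2,\ \lambda>1/2\}$ is invariant. Its geodesics project to $g_2'$-geodesics, traversed at speed $\lambda/f^2\ge1/2$.

Normalizing the projected momentum gives a submersion of this set onto the unit cotangent bundle of $g_2'$. It has bounded derivative and maps orbits to orbits. Hence a tangent vector that grows exponentially modulo the flow direction lifts to a vector that grows exponentially. This gives a positive exponent on a set of positive measure.

A flat torus $(\mathbb T^n,g)$ has a homomorphism $\pi$ onto a flat torus $(\mathbb T^2,g_2)$ that is locally the projection of a Riemannian product. Choose $g_2'$ as before and use $g+\pi^*(g_2'-g_2)$. The same argument applies with $f\equiv1$. ∎
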